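\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Gr}{\operatorname{Gr}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Local injectivity of double fibration transforms]{A criterion for
local injectivity of smooth double fibration transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{44A12, 53C65, 35R30}

\begin{abstract}
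We determine when the weighted integrals of a function over a smooth family
of $k$-dimensional submanifolds, nearly tangent to a hypersurface, determine
the function near that hypersurface for every smooth weight. If the tangent
planes of the family vary freely, this happens exactly when every covector is
conormal to one of the tangent submanifolds. The same condition is equivalent
to local H\"older stability for any one weight. For arbitrary families the
condition is necessary, and a stable form of it is sufficient. No analyticity
is assumed.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the local injectivity problem for generalized Radon
transforms in the smooth category. Let $M$ and $\cG$ be manifolds without
boundary, with $\dim M=n$. A \emph{double fibration} is a closed embedded
submanifold $Z\subset\cG\times M$ whose two projections are submersions. Write
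$$
G_z=\{x:(z,x)\in Z\},\qquad H_x=\{z:(z,x)\in Z\}.
$$
We call $G_z$, and also its label $z$, a \emph{leaf}. The leaves have
dimension $k$, where $1\leq k\leq n-1$, and we fix positive densities $\mu_z$
on them, smooth in all variables. A \emph{weight} is a nowhere vanishing
function $w\in C^\infty(Z)$. The associated transform is
$$
R_wf(z)=\int_{G_z}w(z,x)f(x)\,d\mu_z(x).
$$
It extends by duality to the compactly supported distributions $\cE'(M)$. See
\cite{GS,JR,MST} for this framework and for examples.

Fix $x_0\in M$ and a real $\rho\in C^\infty(M)$ with $\rho(x_0)=0$ and
$\nu_0=d\rho(x_0)\neq0$. A leaf through $x_0$ \emph{touches} $\{\rho=0\}$ at
$x_0$ if the restriction of $\rho$ to it has a nondegenerate local maximum
there. Let $K\subset H_{x_0}$ be a nonempty compact set of touching leaves. We
say that $R_w$ is \emph{locally injective at $K$} if every $f\in\cE'(M)$ with
\begin{equation}\label{eq:local-problem}
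\supp f\subset\{\rho\geq0\},\quad
G_z\cap\supp f\subset\{x_0\}\ \text{for }z\in K,\quad
R_wf=0\ \text{near }K
\end{equation}
vanishes near $x_0$. The middle condition follows from the first if $f$ is
supported close to $x_0$. We say that $R_w$ is \emph{H\"older stable at $K$}
if $x_0$ has a neighborhood $U$ with the following property. For every
neighborhood $O$ of $K$ there are a neighborhood $V$ of $x_0$, $C>0$ and
$\alpha\in(0,1)$ such that
\begin{equation}\label{eq:holder}
\sup_V|f|\leq C\|f\|_{C^1}^{1-\alpha}\Big(\sup_O|R_wf|\Big)^{\alpha}
\end{equation}
for all $f\in C_c^1(U)$ supported in $\{\rho\geq0\}$.

In the analytic category the problem is well understood. Following work of
Boman and Quinto \cite{BQ} and others, Mazzucchelli, Salo and Tzou \cite{MST}
proved local injectivity for analytic fibrations and weights under the Bolker
condition. There a single leaf suffices for $K$.

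In the smooth category both behaviors occur. Boman \cite{Boman93} found a
positive weight for which the transform over lines in the plane is not
injective, and he later showed that local injectivity fails for a dense set of
weights \cite{Boman11}. Goncharov and Novikov \cite{GN} gave a counterexample
for hyperplanes in higher dimensions. On the other hand, Uhlmann and Vasy
\cite{UV} proved local injectivity for geodesics when $n\geq3$ and the
hypersurface is strictly convex. Their theorem was extended to general curves
by Zhou, in the appendix to \cite{UV}, and to matrix weights by Paternain,
Salo, Uhlmann and Zhou \cite{PSUZ}. Vasy \cite{Vasy} gave a semiclassical
proof. For straight lines one can instead argue plane by plane
\cite{Finch,MQ}. Very recently, local injectivity of the unweighted geodesic
transform was also proved on surfaces \cite{Stefanov,TwoLocal}. To our
knowledge there has been no local theorem for general smooth families with
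$k\geq2$, and no necessary and sufficient condition that separates the two
behaviors.

We show that the deciding condition is the following one. Call $K$
\emph{complete} if
$$
\text{every }\xi\in T^*_{x_0}M\text{ is conormal at }x_0
\text{ to some leaf in }K.
$$
This is the visibility condition of tomography, which goes back to Orlov
\cite{Orlov}, imposed on the \emph{touching} leaves alone. Call the fibration
\emph{free at $K$} if the map $H_{x_0}\to\Gr_k(T_{x_0}M)$,
$z\mapsto T_{x_0}G_z$, is a submersion at each point of $K$. For curves and
for hypersurfaces this is just the infinitesimal Bolker condition. It also
holds for the $k$-planes and the $k$-spheres of $\RR^n$, and it persists under
small smooth perturbations of the family.

\begin{thm}\label{thm:main}
Suppose that the fibration is free at $K$. The following are equivalent.
\begin{enumerate}
\item $K$ is complete.
\item $R_w$ is locally injective at $K$ for every weight $w$.
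\item $R_w$ is locally injective at $K$ for all $w$ in some nonempty
$C^\infty$-open subset of the set of weights.
\item $R_w$ is H\"older stable at $K$ for every weight $w$.
\item $R_w$ is H\"older stable at $K$ for some weight $w$.
\end{enumerate}
\end{thm}

For instance, if every $k$-plane in $\ker\nu_0$ is tangent to a leaf in $K$,
these properties hold exactly when $k\leq n-2$. No convexity is required along
leaves outside $K$.

Theorem~\ref{thm:main} follows from two results on arbitrary double
fibrations. The first says that completeness is always necessary.

\begin{thm}\label{thm:necessary}
Suppose that $K$ is not complete. Then no $R_w$ is H\"older stable at $K$.
Moreover, there is $f\in C_c^\infty(M)$ with $x_0\in\supp f$ such that every
weight $w_0$ is a $C^\infty$ limit of weights $w$ for which
\eqref{eq:local-problem} holds. These weights agree with $w_0$ outside a fixed
compact set, and they are positive if $w_0$ is.
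\end{thm}

To state the second, fix Riemannian metrics on $M$ and $\cG$. For
$(z,x)\in Z$, the differential of $H_x\ni z\mapsto T_xG_z$ maps $T_zH_x$ to
$\operatorname{Hom}(T_xG_z,T_xM/T_xG_z)$. Let $\theta$ be a real or complex
covector conormal to $G_z$ at $x$. Composing with $\theta$ gives a bilinear
form $B_\theta$ on $T_zH_x\times T_xG_z$, which we extend complex linearly in
the second variable. Consider the inequality
\begin{equation}\label{eq:bolker}
\sup_{|A|\leq1}|B_\theta(A,T)|\geq c\,|\theta|\,|T|
\qquad\text{for all }T\in T_xG_z\otimes\CC.
\end{equation}
For real $\theta$ it is a quantitative infinitesimal Bolker condition. Call
$K$ \emph{stably complete} if there is $c>0$ with the following property. For
every neighborhood $O$ of $K$ there is a neighborhood $W$ of $(x_0,\nu_0)$ in
$T^*M$ such that, whenever $(x,\nu)\in W$ and $\xi\in T_x^*M$, the covector
$\theta=\xi+i\nu$ is conormal to a leaf $z\in O\cap H_x$ at which
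\eqref{eq:bolker} holds. If the fibration is free at a complete set $K$, then
$K$ is stably complete; see Lemma~\ref{lemma:transversal}.

\begin{thm}\label{thm:sufficient}
If $K$ is stably complete, then $R_w$ is locally injective and H\"older stable
at $K$ for every weight $w$.
\end{thm}

The only case we leave undecided is that of a set which is complete but not
stably complete, and this cannot occur for a free fibration. Note that
Theorem~\ref{thm:necessary} does not exclude injectivity for a particular
weight, as the analytic theory shows.

Both results have global forms.

\begin{thm}\label{thm:global}
Let $\rho\in C^\infty(M)$ be real.
\begin{enumerate}
\item Suppose that for every $x$ with $\rho(x)<0$ we have $d\rho(x)\neq0$, and
that there is a stably complete set $K_x$ of leaves which touch the level set
of $\rho$ at $x$ and otherwise lie in $\{\rho<\rho(x)\}$. If $w$ is a weight,
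$f\in\cE'(M)$ and $R_wf=0$ near every $K_x$, then $f=0$ in $\{\rho<0\}$.
\item Suppose that $D=\{\rho\geq0\}$ is compact, that $\pa D=\{\rho=0\}$ is
nonempty, and that $d\rho\neq0$ there. Let $\cK\subset\cG$ be compact. Suppose
that each leaf in $\cK$ either crosses $\pa D$ transversally somewhere, or
touches $\pa D$ at one point and meets $D$ nowhere else. If at no point of
$\pa D$ the leaves of the second kind form a complete set, then $R_wf=0$ near
$\cK$ for some positive weight $w$ and some smooth $f\neq0$ supported in $D$.
\end{enumerate}
\end{thm}

This settles the limited angle problem for weighted $k$-plane transforms.

\begin{cor}\label{cor:angles}
Let $\cG$ be the manifold of affine $k$-planes in $\RR^n$, and let
$\Sigma\subset\Gr_k(\RR^n)$ be compact. The following are equivalent.
\begin{enumerate}
\item For every positive weight $w$, the only $f\in\cE'(\RR^n)$ for which
$R_wf$ vanishes near all planes with direction in $\Sigma$ is $f=0$.
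\item There is $\nu\neq0$ such that for every $\xi\in\RR^n$ some
$\Pi\in\Sigma$ is orthogonal to both $\nu$ and $\xi$.
\end{enumerate}
\end{cor}

For lines in $\RR^3$, condition (2) says that $\Sigma$ \emph{contains} a great
circle. Thus Orlov's condition, that $\Sigma$ meet every great circle, is not
enough. We also obtain the number of parameters that a family must have.

\begin{cor}\label{cor:parameters}
If $k=n-1$, no set $K$ is complete. If $\dim\cG<n+k$, then for every $x_0$ and
almost every $\nu_0$, no set $K$ is complete. Conversely, for each $k\leq n-2$
there is a family of $k$-planes in $\RR^n$ with $\dim\cG=n+k$ which has a
stably complete set at every strictly convex boundary point whose normal lies
in a certain nonempty open set.
\end{cor}

We prove Theorem~\ref{thm:sufficient} by a Carleman estimate. The use of
convexified level sets and an exponential weight for this problem is due to
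Uhlmann and Vasy \cite{UV}. The use of a large parameter $\tau$ in the weight,
together with leaves tilted by $O(\tau^{-1/2})$, is due to Vasy \cite{Vasy}.
Those papers invert a modified normal operator. Here we show instead that the
transpose of $R_w$ produces a wave packet of almost any shape at the complex
frequency $\xi+i\tau\nu$, using only leaves close to a single leaf conormal to
that frequency. This leaf need not depend continuously on $\xi$. The
counterexamples use Boman's method \cite{Boman93} of summing oscillating
layers and then correcting the weight.

Section~\ref{sec:packets} sets up the wave packet norms.
Section~\ref{sec:injectivity} contains the Carleman estimate and the proof of
Theorem~\ref{thm:sufficient}. In Section~\ref{sec:failure} we construct the
counterexamples and deduce the remaining statements.

\section{Wave packet norms}\label{sec:packets}

We use a version, with a parameter, of the wave packets of C\'ordoba and
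Fefferman \cite{CF}. For $\tau\geq1$ and $\xi\in\RR^n$ put
$$
\Lambda=\Lambda(\xi)=\tau+|\xi|,\qquad s=\Lambda^{-1/2}.
$$
For a Schwartz function $g\in\cS=\cS(\RR^n)$, called the profile, let
$$
g_{x,\xi}(x')=s^{-n}e^{i\xi\cdot(x'-x)}g\big((x'-x)/s\big).
$$
Fix $\chi\in\cS$ whose Fourier transform $\hat\chi$ takes values in $[0,1]$,
is supported in $|\omega|\leq1/2$, and equals $1$ on $|\omega|\leq1/4$. For
$N\geq0$ and $u\in\cE'(\RR^n)$ define
$$
\|u\|_{\tau,N}=\sup_{x,\xi}\Lambda(\xi)^{-N}|\langle u,\chi_{x,\xi}\rangle|.
$$
All pairings are bilinear. The next lemma is of a kind familiar from the
theory of modulation spaces. We need it uniformly in $\tau$.

\begin{lemma}\label{lemma:profile}
For each $N\geq0$ there is a continuous seminorm $p$ on $\cS$, independent of
$\tau\geq1$, such that
\begin{equation}\label{eq:profile}
\Lambda(\xi)^{-N}|\langle u,g_{x,\xi}\rangle|\leq p(g)\|u\|_{\tau,N}
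\end{equation}
for all $u$, $g$, $x$ and $\xi$.
\end{lemma}

\begin{proof}
By translation we may take $x=0$. Write $\Lambda',s'$ for the parameters of a
second frequency $\xi'$, and set
$$
\Theta(\omega)=\int\hat\chi\big(s'(\omega-\xi')\big)^2(s')^n\,d\xi'.
$$
On the support of the integrand,
$|\omega-\xi'|\leq(\Lambda')^{1/2}/2\leq\Lambda'/2$, so
$\Lambda'/2\leq\Lambda(\omega)\leq3\Lambda'/2$. The factor $\hat\chi$ equals
$1$ when $|\omega-\xi'|\leq\Lambda(\omega)^{1/2}/8$. Hence, uniformly in
$\tau$,
$$
\Theta\geq C^{-1},\qquad
|\pa^\beta\Theta(\omega)|\leq C_\beta\Lambda(\omega)^{-|\beta|/2}.
$$
Define $v_{\xi'}\in\cS$ by
$$
\hat v_{\xi'}(\omega)=\Theta(\omega)^{-1}\hat\chi\big(s'(\omega-\xi')\big)\,
\hat g\big(s(\omega-\xi)\big).
$$
Taking Fourier transforms shows that
\begin{equation}\label{eq:reproduce}
g_{0,\xi}=\iint\chi_{x',\xi'}\,v_{\xi'}(x')\,(s')^n\,dx'\,d\xi',
\end{equation}
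with convergence in $\cS$.

Let $\Delta=1+s|\xi'-\xi|$. Since $s\leq1$, we have
$\Lambda'/\Lambda\leq\Delta$, and so $s/s'\leq\Delta^{1/2}$. We also have
$s'/s\leq2\Delta$. This is clear if $\Lambda'\geq\Lambda/2$; otherwise
$|\xi'-\xi|\geq\Lambda/2$, and then $s'/s\leq\Lambda^{1/2}\leq2\Delta$. On the
support of $\hat v_{\xi'}$,
$$
1+s|\omega-\xi|\geq\Delta-\Delta^{1/2}/2\geq\Delta/2.
$$
The $L^1$ norm of $v_{\xi'}$ is bounded by a constant times the $C^{n+1}$ norm
of $\hat v_{\xi'}$ as a function of $s'(\omega-\xi')$. Thus for every $L$
there is a continuous seminorm $p_L$, independent of $\tau$, with
$\|v_{\xi'}\|_{L^1}\leq p_L(g)\Delta^{-L}$. By \eqref{eq:reproduce},
$$
\Lambda^{-N}|\langle u,g_{0,\xi}\rangle|\leq
2^np_L(g)\|u\|_{\tau,N}\int\Delta^{N+n-L}s^n\,d\xi'.
$$
For $L>N+2n$ the integral is a finite constant.
\end{proof}

We record three consequences of the definition and the lemma. First, packets
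centered away from the support of $u$ contribute little. For fixed $r_1>0$ and
$N$, and for $\tau$ large independently of $u$,
\begin{equation}\label{eq:far}
\operatorname{dist}(x,\supp u)\geq r_1\ \Longrightarrow\
\Lambda^{-N}|\langle u,\chi_{x,\xi}\rangle|\leq\tfrac14\|u\|_{\tau,N}.
\end{equation}
Indeed, let $\kappa_0$ be a cutoff supported in the open unit ball and equal
to $1$ near $0$. We may replace the profile $\chi(X)$ by
$(1-\kappa_0(sX/r_1))\chi(X)$, which tends to $0$ in $\cS$ as $s\to0$.

Second, for some $L=L(N)$ and all test functions $\psi$ supported in the unit
ball,
\begin{equation}\label{eq:test}
|\langle u,\psi\rangle|\leq C\tau^L\|\psi\|_{C^L}\|u\|_{\tau,N}.
\end{equation}
This is \eqref{eq:profile} with $x=\xi=0$ and $g(X)=s^n\psi(sX)$.

Third, let $\phi$ be smooth and real, and let $v\in\cE'$ have order $l$. If
$\phi>\delta$ on $\supp v$, where $\delta\in\RR$, and $N\geq l+n/2$, then
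\begin{equation}\label{eq:upper}
\|e^{-\tau\phi}v\|_{\tau,N}\leq C_ve^{-\delta\tau}.
\end{equation}
This holds because each derivative of $e^{-\tau\phi}\chi_{x,\xi}$ costs a
factor $O(\Lambda)$. For bounded $v$ one can take
$C_v=\|\chi\|_{L^1}\|v\|_{L^\infty}$.

\section{Local injectivity}\label{sec:injectivity}

We use coordinates on $M$ centered at $x_0$, and write $\BB_r$ for the open
ball of radius $r$ about $0$. Changing the metrics only changes the constant
in \eqref{eq:bolker}, so we use the Euclidean metric in these coordinates. We
begin with a test for stable completeness.

\begin{lemma}\label{lemma:transversal}
Suppose that there is $C_0$ such that every unit covector $\eta\perp\nu_0$ is
conormal at $x_0$ to a leaf $z\in K$ for which the map
\begin{equation}\label{eq:joint}
T_zH_{x_0}\to T^*_{x_0}G_z\oplus T^*_{x_0}G_z,\qquad
A\mapsto\big(B_{\nu_0}(A,\cdot),B_\eta(A,\cdot)\big)
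\end{equation}
has a right inverse of norm at most $C_0$. Then $K$ is stably complete. The
hypothesis holds if $K$ is complete and the fibration is free at $K$.
\end{lemma}

\begin{proof}
Let $O$ be a neighborhood of $K$. Consider the equations
$\nu|_{T_xG_z}=\eta|_{T_xG_z}=0$ for the unknown $z\in H_x$. At the given
solutions their differential is \eqref{eq:joint}. Let $\eta_0\perp\nu_0$ be a
unit covector. By the implicit function theorem, for $(x,\nu,\eta)$ near
$(x_0,\nu_0,\eta_0)$ there is a solution $z\in O$ at which the corresponding
map has a right inverse of norm at most $2C_0$. The set of such $\eta_0$ is
compact. Hence there is a neighborhood $W$ of $(x_0,\nu_0)$, on which
$|\nu_0|/2\leq|\nu|\leq2|\nu_0|$, such that this holds for all $(x,\nu)\in W$
and all unit $\eta\perp\nu$.

Given $\xi$, write $\theta=\xi+i\nu=(a+i)\nu+b\eta$ with $a,b$ real and
$\eta\perp\nu$ a unit covector, and take the leaf just found. For a complex
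tangent vector $T$ of this leaf, choose a real unit covector $e$ on the leaf
with $|e(T)|\geq|T|/\sqrt2$. Taking for $A$ preimages of $(e,0)$ and of
$(0,e)$ gives
$$
\sup_{|A|\leq1}|B_\theta(A,T)|\geq
\frac{\max(|a+i|,|b|)}{2\sqrt2\,C_0}\,|T|.
$$
This is \eqref{eq:bolker}, with a constant independent of $O$.

If the fibration is free, \eqref{eq:joint} is onto whenever $\eta$ is conormal
to $z\in K$, because $\nu_0$ and $\eta$ are independent. The set of such pairs
$(z,\eta)$ is compact, which gives $C_0$.
\end{proof}

For the rest of the section, $K$ is stably complete and $w$ is a fixed weight.
Put
$$
\phi(x)=\rho(x)+\ep|x|^2,
$$
where $\ep>0$ is so small that $\phi$ still has a nondegenerate maximum at $0$
on every leaf in $K$.

\begin{prop}\label{prop:carleman}
There is $r>0$ with the following property. For every neighborhood $O$ of $K$
there is $\kappa\in C_c^\infty(\BB_r)$, equal to $1$ near $0$, such that for
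every $N\geq k/2$ and some $C$,
\begin{equation}\label{eq:carleman}
\|e^{-\tau\phi}\kappa f\|_{\tau,N}\leq
C\|e^{-\tau\phi}(1-\kappa)f\|_{\tau,N}+e^{C\tau}\|R_wf\|_{L^\infty(O)}
\end{equation}
whenever $\tau\geq C$, $f\in\cE'(\BB_r)$ and the left side is finite.
\end{prop}

We first describe the leaves near $K$ as graphs. Let $d=n-k$ and
$m=\dim H_{x_0}$. Given $z_0\in K$, rotate the coordinates so that
$x=(t,y)\in\RR^k\times\RR^d$ and $T_0G_{z_0}=\{y=0\}$. Near $(z_0,0)$ the
manifold $Z$ is a graph $y=\Gamma(z,t)$. Since $Z\to M$ is a submersion, we
can use $\Gamma(z,0)$ as $d$ of the coordinates on $\cG$. Let $a\in\RR^m$ be
the remaining ones.

By compactness, finitely many such charts cover a neighborhood $O_0$ of $K$.
We choose them, together with $r_0,c_0>0$, so that $|d\phi|$ is bounded below
on $\BB_{r_0}$ and the following hold in each chart:
\begin{itemize}
\item the graph description of $Z$ is valid for $x\in\BB_{r_0}$;
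\item for each $|t|\leq r_0$ the functions $(a,\Gamma(z,t))$ are coordinates
on the chart;
\item $\Gamma$, these coordinate changes and their inverses have bounded
derivatives of all orders;
\item for $|t|\leq r_0$,
\begin{equation}\label{eq:concave}
\pa_t^2\big[\phi(t,\Gamma(z,t))\big]\leq-2c_0\operatorname{Id}.
\end{equation}
\end{itemize}

For a smooth compactly supported density $h$ on $\cG$, define the smooth
function $R_w^th$ on $\BB_{r_0}$ by
$\langle R_wf,h\rangle=\int f\,R_w^th\,dx$. Given $r\leq r_0/2$, fix
$\kappa_1\in C_c^\infty(\BB_{2r})$ equal to $1$ near $\overline{\BB_r}$. The
next lemma is the main step.

\begin{lemma}\label{lemma:packets}
The following holds if $r$ is small enough, depending only on the charts and
on the constant $c$ in \eqref{eq:bolker}. Let $\tau_j\to\infty$,
$x_j\in\BB_r$ and $\xi_j\in\RR^n$, and let $z_j\in H_{x_j}$ lie in a compact
subset of $O_0$. Suppose that
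$$
\theta_j=\xi_j+i\tau_j\,d\phi(x_j)
$$
is conormal to $G_{z_j}$ at $x_j$ and satisfies \eqref{eq:bolker}. Put
$\Lambda_j=\tau_j+|\xi_j|$ and $s_j=\Lambda_j^{-1/2}$.

Then, after passing to a subsequence, there is a dense subspace of $\cS$ with
the following property. For each $g$ in it and for large $j$ there are smooth
densities $h_j$, supported within distance $O(s_j)$ of $z_j$, such that
$\int|h_j|\leq Cs_j^{-k}e^{C\tau_j}$ and
\begin{equation}\label{eq:packet}
\kappa_1e^{\tau_j(\phi-\phi(x_j))}R_w^th_j=(g_j)_{x_j,\xi_j},
\qquad g_j\to g\ \text{in }\cS.
\end{equation}
\end{lemma}

\begin{proof}
Pass to a subsequence along which $x_j$, $z_j$, $\theta_j/\Lambda_j$ and
$\sigma_j=\tau_j/\Lambda_j$ converge, with the $z_j$ and their limit in one
chart. Let $\sigma=\lim\sigma_j\in[0,1]$. Since $|d\phi|$ is bounded above and
below, $|\theta_j|$ is comparable to $\Lambda_j$.

Translate $x_j$ to the origin. Near $z_j$ use the coordinates $(a,b)$, where
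$a$ is translated to vanish at $z_j$ and $(0,b)$ is the point of the leaf with
$t=0$. The leaves become
$$
y=b+\gamma_j(a,b,t),\qquad\gamma_j(a,b,0)=0,
$$
and only $|t|<3r$ is relevant. For small $r$ we have
$|\pa_b\gamma_j|\leq1/2$. Thus, for $(a,b)$ near $0$, the equation determines
$b=\beta_j(a,x)$ smoothly. Let $\phi_j$ denote $\phi-\phi(x_j)$ in the
translated coordinates, and let $\nu_j=d\phi_j(0)$. The functions
$\gamma_j,\beta_j,\phi_j$ have uniformly bounded derivatives and converge in
$C^\infty$ near the origin. We now drop the index $j$ from these functions and
from $\tau,\xi,\theta,\nu,\Lambda,s$.

Split covectors as $\theta=(\theta',\theta'')\in\CC^k\times\CC^d$.
Conormality and the definition of $B_\theta$ give
\begin{equation}\label{eq:coordinates}
\theta'=-\theta''\cdot\pa_t\gamma(0),\qquad
B_\theta(A,T)=\theta''\cdot\pa_a\pa_t\gamma(0)[A,T].
\end{equation}
For $q\in C_c^\infty(\RR^m\times\RR^d)$ set
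$$
h_j=s^{-n-m}e^{i\theta''\cdot b}\,q(a/s,b/s)\,|da\,db|.
$$
This has the stated support and satisfies the stated bound. Use $(a,x)$ as
coordinates on $Z$, and substitute $a=sA$ and $x=sX$, with $X=(T,Y)$. We
obtain the identity in \eqref{eq:packet} with
\begin{equation}\label{eq:gj}
g_j(X)=\int\tilde w_j(sA,sX)\,q\big(A,\beta(sA,sX)/s\big)\,e^{E_j(A,X)}\,dA,
\end{equation}
where
$$
E_j(A,X)=\tau\phi(x)+i\theta''\cdot\beta(a,x)-i\xi\cdot x.
$$
Here $\tilde w_j$ is the product of $\kappa_1$, $w$ and a positive Jacobian.
It has uniformly bounded derivatives, and $\tilde w_j(0)\to w_*\neq0$.

We can write $E_j(A,X)=s^{-2}e_j(sA,sX)$, where the $e_j$ have uniformly
bounded derivatives and converge in $C^\infty$ near $0$. By
\eqref{eq:coordinates}, $e_j(0)=0$ and $de_j(0)=0$.

\emph{Step 1: the $g_j$ are bounded in $\cS$.} On the support of the integrand
in \eqref{eq:gj} we have $a,b=O(s)$, and hence $|Y|\leq C(1+|T|)$. There the
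first derivatives of $E_j$ are $O(1+|T|)$ and its higher derivatives are
$O(1)$. All derivatives of the two other factors are $O(1)$.

Next, $\Re E_j=\tau(\phi(x)-\nu''\cdot b)$, and
$\phi(0,b)=\nu''\cdot b+O(s^2)$. The gradient of
$t\mapsto\phi(t,b+\gamma(a,b,t))$ at $t=0$ vanishes when $a=b=0$, because
$\nu$ is conormal to $G_{z_j}$. It is therefore $O(s)$. With
\eqref{eq:concave} and $\tau s^2=\sigma_j$, this gives
\begin{equation}\label{eq:real-part}
\Re E_j\leq\sigma_j\big(C+C|T|-c_0|T|^2\big)\leq C'.
\end{equation}

Since $\sigma_j$ may tend to $0$, the decay in $T$ has to come from the
integration in $A$. We have
$$
\pa_a\beta=-(\operatorname{Id}+\pa_b\gamma)^{-1}\pa_a\gamma
=-\pa_a\pa_t\gamma(0)[\cdot,t]+O\big(|t|(|t|+|a|+|b|)\big).
$$
By \eqref{eq:bolker} and \eqref{eq:coordinates},
$$
|\pa_AE_j|=s|\theta''\cdot\pa_a\beta|
\geq s|\theta||t|\big(c_1-C_1(|t|+|a|+|b|)\big),
$$
where $c_1,C_1>0$ depend only on $c$ and the charts. Require
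$3C_1r\leq c_1/4$. As $s|\theta||t|=|T||\theta|/\Lambda$, we then have
$|\pa_AE_j|\geq c_2|T|$ for large $j$, with $c_2>0$.

For $|T|\geq1$, the operator
$|\pa_AE_j|^{-2}\,\overline{\pa_AE_j}\cdot\pa_A$ reproduces $e^{E_j}$. Its
coefficients are $O(|T|^{-1})$, together with all their $A$-derivatives.
Differentiate \eqref{eq:gj} $l$ times in $X$, and then integrate by parts $L$
times with this operator. By \eqref{eq:real-part} the result is
$O(|T|^{l-L})$. For $|T|\leq1$ all derivatives of $g_j$ are bounded. Since
$|Y|\leq C(1+|T|)$ on the support, the $g_j$ are bounded in $\cS$.

\emph{Step 2: the limit.} Let $P=\lim\pa_t\gamma_j(0)$, and use the linear
coordinates $T$ and $Y'=Y-PT$. Then $\beta(sA,sX)/s\to Y'$, and $E_j$
converges to a quadratic form, both locally uniformly. Because
$\gamma(a,b,0)=0$, the only quadratic Taylor term of $\gamma$ that involves
$a$ is $\pa_a\pa_t\gamma(0)[a,t]$. The limit of $E_j$ is therefore
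$$
E(T,Y')-i(\mathsf BA)\cdot T,\qquad
(\mathsf BA)\cdot T=\lim B_{\theta_j/\Lambda_j}(A,T),
$$
for some complex quadratic form $E$. Inequality \eqref{eq:bolker} passes to
the limit, so the complex linear extension $\mathsf B:\CC^m\to\CC^k$ is onto.
Bounded sets in $\cS$ are relatively compact, so Step 1 shows that $g_j$
converges in $\cS$ to
$$
g_q(T,Y')=w_*\,e^{E(T,Y')}\int q(A,Y')\,e^{-i(\mathsf BA)\cdot T}\,dA.
$$

\emph{Step 3: the functions $g_q$ form a dense subspace of $\cS$.} They form a
subspace because $g_q$ is linear in $q$. Let $u\in\cS'$ annihilate it. We show
that $u=0$ by taking $q=q_1(A)q_2(Y')$.

Suppose first that $\sigma=0$. Then $\lim\theta_j/\Lambda_j$ is real, so $E$
is purely imaginary and $\mathsf B$ maps $\RR^m$ onto $\RR^k$. As $q_1$
varies, $\int q_1(A)e^{-i(\mathsf BA)\cdot T}dA$ runs through all functions of
$T$ with Fourier transform in $C_c^\infty(\RR^k)$. Their products with the
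functions $q_2$ span a dense subspace of $\cS$. Multiplication by $e^E$ is an
automorphism of $\cS$, so $u=0$.

Suppose now that $\sigma>0$. By \eqref{eq:real-part},
$\Re E\leq C+C|T|-\sigma c_0|T|^2$ for $Y'\in\supp q_2$. Hence
$$
\Psi(\lambda)=\big\langle u,\,q_2(Y')e^{E(T,Y')}e^{-i\lambda\cdot T}\big\rangle
$$
is an entire function on $\CC^k$. Since $q_1$ is arbitrary,
$\Psi\circ\mathsf B$ vanishes on $\RR^m$, and so on $\CC^m$. As $\mathsf B$ is
onto, $\Psi=0$. Fourier inversion in $T$ now shows that $u$ annihilates
$e^Eq_0(T)q_2(Y')$ for every $q_0\in C_c^\infty(\RR^k)$. Thus $e^Eu=0$ as a
distribution, and $u=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:carleman}]
Take $r$ from Lemma~\ref{lemma:packets}. Given $O$, choose a neighborhood $O'$
of $K$ whose closure is compact and lies in the interior of $O\cap O_0$. Let
$W$ correspond to $O'$ in the definition of stable completeness. Since
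$d\phi(0)=\nu_0$, there is $r_1\in(0,r/2)$ such that $(x,d\phi(x))\in W$ for
$|x|\leq2r_1$. Take $\kappa\in C_c^\infty(\BB_{r_1})$ equal to $1$ near $0$.

Suppose that \eqref{eq:carleman} fails for every $C$. Then there are
$\tau_j\geq j$ and $f_j\in\cE'(\BB_r)$ such that
$u_j=e^{-\tau_j\phi}\kappa f_j$ and $v_j=e^{-\tau_j\phi}(1-\kappa)f_j$ satisfy
$$
\|u_j\|_{\tau_j,N}=1,\qquad\|v_j\|_{\tau_j,N}\leq1/j,\qquad
\|R_wf_j\|_{L^\infty(O)}\leq e^{-j\tau_j}.
$$
Choose $(x_j,\xi_j)$ with
$\Lambda_j^{-N}|\langle u_j,\chi_{x_j,\xi_j}\rangle|\geq1/2$. By
\eqref{eq:far}, $|x_j|\leq2r_1$ for large $j$. Apply stable completeness to
$\xi_j/\tau_j+i\,d\phi(x_j)$. It gives leaves $z_j\in O'$ which satisfy the
hypotheses of Lemma~\ref{lemma:packets}.

Let $p$ be the seminorm of Lemma~\ref{lemma:profile}. In the dense subspace
given by Lemma~\ref{lemma:packets}, choose $g$ with $p(\chi-g)\leq1/4$. By
\eqref{eq:packet},
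$$
\big\langle u_j+v_j,(g_j)_{x_j,\xi_j}\big\rangle
=e^{-\tau_j\phi(x_j)}\langle R_wf_j,h_j\rangle.
$$
For large $j$ the density $h_j$ is supported in $O$. Also
$\Lambda_j^{-N}s_j^{-k}\leq1$. Writing $\chi=(\chi-g_j)+g_j$ and using
Lemma~\ref{lemma:profile}, we obtain
$$
\tfrac12\leq p(\chi-g_j)+p(g_j)/j+Ce^{(C-j)\tau_j}.
$$
The right side tends to $p(\chi-g)\leq1/4$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sufficient}]
Let $f\in\cE'(\BB_r)$ be supported in $\{\rho\geq0\}$, and let $O$ and
$\kappa$ be as in Proposition~\ref{prop:carleman}. On $\{\rho\geq0\}$ we have
$\phi\geq\ep|x|^2$. Hence there is $\delta>0$, independent of $f$, with
$\phi>3\delta$ on the support of $(1-\kappa)f$. Let $V_0$ be a small ball about
$0$ on which $\kappa=1$ and $\phi<\delta$. For $\psi\in C_c^\infty(V_0)$,
$$
\langle f,\psi\rangle=\langle e^{-\tau\phi}\kappa f,e^{\tau\phi}\psi\rangle.
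$$
Take $N=l+n/2$, where $l$ is the order of $f$. By \eqref{eq:upper} the left
side of \eqref{eq:carleman} is finite. Combining \eqref{eq:test},
\eqref{eq:carleman} and \eqref{eq:upper}, we get
\begin{equation}\label{eq:final}
|\langle f,\psi\rangle|\leq C\|\psi\|_{C^L}
\big(C_fe^{-\delta\tau}+e^{C\tau}\|R_wf\|_{L^\infty(O)}\big),\qquad\tau\geq C.
\end{equation}
For bounded $f$ we may take $C_f=\|f\|_{L^\infty}$.

Suppose that $f\in\cE'(M)$ satisfies \eqref{eq:local-problem}. Let
$\kappa_2\in C_c^\infty(\BB_r)$ equal $1$ near $0$. The compact support of
$(1-\kappa_2)f$ misses the leaves in $K$. Since $Z$ is closed, it also misses
all nearby leaves. Thus $R_w(\kappa_2f)=0$ on a neighborhood $O$ of $K$. Apply
\eqref{eq:final} to $\kappa_2f$ and let $\tau\to\infty$. It follows that $f=0$
near $0$.

For \eqref{eq:holder}, take $U=\BB_r$ and a ball $V\Subset V_0$ about $0$.
Normalize $\|f\|_{C^1}=1$ and put $\varrho=\sup_O|R_wf|$. We may assume that
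$\varrho$ is small and positive. Choosing $e^{-(C+\delta)\tau}=\varrho$ in
\eqref{eq:final} gives
$|\langle f,\psi\rangle|\leq C\|\psi\|_{C^L}\varrho^{\alpha_1}$ for some
$\alpha_1\in(0,1)$. Let $\psi$ be a mollifier of width $\ell$ centered at a
point of $V$. Then
$$
\sup_V|f|\leq C\big(\ell+\ell^{-n-L}\varrho^{\alpha_1}\big),
$$
and the choice $\ell=\varrho^{\alpha_1/(n+L+1)}$ proves \eqref{eq:holder}.
\end{proof}

\begin{rem}
The proof also applies when $f$ is vector valued and $w$ takes values in
injective matrices. One takes $q$ vector valued. The constant $w_*$ is then
replaced by a surjective matrix, so the profiles $g_q$ remain dense.
\end{rem}

\section{Failure of injectivity}\label{sec:failure}

The local and the global counterexamples come from one construction. An empty
set of leaves counts as not complete.

\begin{prop}\label{prop:boman}
Let $\Omega\Subset M$ be open, let $D=\overline\Omega\cap\{\rho\geq0\}$, and
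let $S\subset\Omega\cap\{\rho=0\}$ be a nonempty compact set on which
$d\rho\neq0$. Let $K\subset\cG$ be compact. Suppose that each leaf in $K$
meets $D$ in exactly one point, that this point lies in $S$, and that the leaf
touches $\{\rho=0\}$ there. Suppose also that $K\cap H_x$ is not complete for
any $x\in S$.

Then there is a real $f\in C_c^\infty(\Omega)$ with $S\subset\supp f\subset D$
and with the following properties.
\begin{enumerate}
\item $f$ takes both signs on every leaf which crosses $\{\rho=0\}$
transversally at a point of $S$.
\item Every weight $w_0$ is a $C^\infty$ limit of weights $w$ with $R_wf=0$
near $K$. They agree with $w_0$ outside a fixed compact set, and they are
positive if $w_0$ is.
\end{enumerate}
\end{prop}

\begin{proof}
For $x\in S$ choose a smooth real function $\psi$ such that $d\psi(x)$ is
conormal to no leaf in $K\cap H_x$. Since $K$ is compact and $Z$ is closed,
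$|d(\psi|_{G_z})|$ is bounded below near $x$ for all $z$ near $K$. By
compactness of $S$ we obtain open sets $V_l\Subset\Omega_l\Subset\Omega$ and
functions $\psi_l$, $1\leq l\leq L$, and a relatively compact neighborhood $O$
of $K$, such that the $V_l$ cover $S$ and
\begin{equation}\label{eq:nonstationary}
|d(\psi_l|_{G_z})|\geq c>0\quad\text{on }G_z\cap\Omega_l,\qquad z\in O.
\end{equation}
Let $\kappa_l\in C_c^\infty(\Omega_l)$ be real and equal to $1$ on $V_l$.

Shrink $O$. For $z\in O$ the set $G_z\cap D$ then lies in a small graph piece
of the leaf on which $\rho$ is strictly concave, and which is contained in one
of the $V_l$. On this piece $\rho$ has a nondegenerate maximum, whose value
$\delta(z)$ is a smooth function on $O$ that vanishes on $K$. The set
$G_z\cap D$ is empty if $\delta(z)<0$ and is a point if $\delta(z)=0$. If
$\delta(z)>0$ it is a disc on which $\rho$ takes all values in
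$[0,\delta(z)]$.

\emph{The function $f$.} We need a smooth real function $F(u,\vartheta)$ on
$\RR\times(\RR/2\pi\mathbb Z)$, compactly supported in $1<u<2$, with two
properties. Its mean in $\vartheta$ is zero for each $u$, and it takes values
$\geq1/2$ and values $\leq-1/2$ on every path from $u=1$ to $u=2$. To construct
it, take $F_0\in C_c^\infty((-\ep_0,\ep_0))$ with range $[-1,1]$, and subtract
from
$$
F_0\big(u-\tfrac32-\tfrac14\cos\vartheta\big)
$$
its mean in $\vartheta$. The displayed function takes both values $\pm1$ on
every such path, and its mean is $O(\ep_0^{1/2})$. So any small $\ep_0$ will
do.

Let $l(j)\in\{1,\dots,L\}$ be congruent to $j$ modulo $L$, and define
$$
f=\sum_{j\geq1}f_j,\qquad
f_j=2^{-j^2}\kappa_{l(j)}\,F\big(2^j\rho,4^j\psi_{l(j)}\big).
$$
The $f_j$ are supported in the disjoint layers $2^{-j}<\rho<2^{1-j}$, and
\begin{equation}\label{eq:fj}
|\pa^\beta f_j|\leq C_\beta2^{-j^2}4^{j|\beta|}.
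\end{equation}
Hence $f\in C_c^\infty(\Omega)$, and $f=0$ where $\rho\leq0$. A short curve
transversal to $\{\rho=0\}$ at a point of $S\cap V_l$ crosses, inside $V_l$,
all layers with $j$ large. On those with $l(j)=l$ the function $f$ takes both
signs along the curve. This proves (1) and the inclusion $S\subset\supp f$.

\emph{Estimates on the leaves.} We may assume that $|\delta|<1$ on $O$. Let
$z\in O$ have $\delta(z)>0$, and define $J$ by $2^{-J}<\delta(z)\leq2^{1-J}$.
Only the $f_j$ with $j\geq J$ have supports that meet $G_z$ or the leaves very
close to it.

Expand $F=\sum_{p\neq0}F_p(u)e^{ip\vartheta}$. The coefficients decrease
rapidly in $C^\infty$. By \eqref{eq:nonstationary} we can integrate by parts
along the leaf in each term of $R_{w_0}f_j$. Each integration by parts gains
$4^{-j}$ from the phase and loses at most $2^j$ from the amplitude. Each
$z$-derivative costs $O(|p|4^j)$. Summing over $p$ and over $j\geq J$ gives,
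for all $\beta$ and $N$,
\begin{equation}\label{eq:small-data}
|\pa_z^\beta R_{w_0}f(z)|\leq C_{\beta,N}2^{-J^2-NJ}.
\end{equation}

Put $Q(z)=\int_{G_z}f^2\,d\mu_z$. By \eqref{eq:fj},
\begin{equation}\label{eq:Q-upper}
|\pa_z^\beta Q(z)|\leq C_\beta2^{-2J^2}4^{J|\beta|},\qquad
\sup_{G_z}|\pa^\beta f|\leq C_\beta2^{-J^2}4^{J|\beta|}.
\end{equation}
For a lower bound, choose $l$ with $G_z\cap D\subset V_l$, and choose
$j\in\{J+1,\dots,J+L\}$ with $l(j)=l$. A path in $G_z\cap D$ crosses the
$j$-th layer, so $|f_j|\geq2^{-j^2}/2$ at some point of the leaf. By
\eqref{eq:fj}, $|f_j|\geq2^{-j^2}/4$ on a ball of radius $c4^{-j}$ in the
leaf. Therefore
\begin{equation}\label{eq:Q-lower}
Q(z)\geq c\,2^{-2j^2}4^{-kj}\geq c'\,2^{-2J^2-CJ}.
\end{equation}

\emph{The weight.} On the part of $Z$ over $O$ define
$$
e(z,x)=\frac{R_{w_0}f(z)}{Q(z)}\,f(x)\quad\text{if }\delta(z)>0,\qquad
e(z,x)=0\quad\text{if }\delta(z)\leq0.
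$$
By \eqref{eq:small-data}, \eqref{eq:Q-upper} and \eqref{eq:Q-lower}, the powers
of $2^{J^2}$ cancel in every derivative of $e$. Thus on $\{\delta>0\}$ every
derivative of $e$ is $O(\delta^N)$ for every $N$, and $e$ is smooth.

Take $\zeta\in C_c^\infty(O)$ equal to $1$ near $K$, and
$\zeta_0\in C_c^\infty(\RR)$ equal to $1$ near $0$, both real. For $\ep>0$ set
$$
w=w_0-\zeta(z)\,\zeta_0\big(\delta(z)/\ep\big)\,e.
$$
The correction is supported in a fixed compact set and is real if $w_0$ is. It
tends to $0$ in $C^\infty$ as $\ep\to0$, because $e$ is flat at $\delta=0$. So
for small $\ep$ the function $w$ is a weight, positive if $w_0$ is. Near $K$
both cutoffs equal $1$. There $R_wf=0$: this follows from the definition of
$e$ if $\delta>0$, and from $f|_{G_z}=0$ if $\delta\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:necessary}]
Apply Proposition~\ref{prop:boman} with $S=\{x_0\}$ and with $\Omega$ a ball
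about $x_0$, so small that the leaves in $K$ meet
$\overline\Omega\cap\{\rho\geq0\}$ only at $x_0$. This gives $f$ and the
weights.

For the statement on stability, take $\psi$ with $d\psi(x_0)$ conormal to no
leaf in $K$. As above, there are relatively compact neighborhoods $\Omega_1$ of
$x_0$ and $O$ of $K$ on which \eqref{eq:nonstationary} holds for $\psi$, and we
may assume $d\psi\neq0$ on $\Omega_1$. Given any neighborhoods $U$ and $V$ of
$x_0$, choose a nonzero
$\kappa\in C_c^\infty(U\cap V\cap\Omega_1\cap\{\rho>0\})$, and put
$f_\lambda=\kappa\cos(\lambda\psi)$. As $\lambda\to\infty$,
$\sup_V|f_\lambda|$ stays bounded below and $\|f_\lambda\|_{C^1}=O(\lambda)$.
Integration by parts gives $\sup_O|R_wf_\lambda|=O(\lambda^{-\infty})$. So
\eqref{eq:holder} fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lemma:transversal} and Theorem~\ref{thm:sufficient}, (1) implies
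(2) and (4). These imply (3) and (5) respectively. Each of (3) and (5) implies
(1) by Theorem~\ref{thm:necessary}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
For (1), suppose that the minimum of $\rho$ on $\supp f$ is negative and is
attained at $x$. Then \eqref{eq:local-problem} holds for $\rho-\rho(x)$ and
$K_x$. Theorem~\ref{thm:sufficient} gives $x\notin\supp f$, a contradiction.

For (2), let $K$ be the set of leaves of the second kind. Transversal crossing
is an open condition, so $K$ is compact. Apply Proposition~\ref{prop:boman}
with $S=\pa D$, $\Omega\supset D$ and $w_0=1$. We obtain $f$, and a positive
weight for which the transform of $f$ vanishes near $K$.

On a leaf $z_0\in\cK\setminus K$ the function $f$ takes both signs. Choose
nonnegative $b_\pm\in C_c^\infty(\{\pm f>0\})$ which do not vanish identically
on this leaf. For a large constant $C$ we have $R_{1+Cb_+}f>0$ and
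$R_{b_-}f<0$ near $z_0$. Over that neighborhood the function
$$
1+Cb_+(x)-\frac{R_{1+Cb_+}f(z)}{R_{b_-}f(z)}\,b_-(x)
$$
is a positive weight which annihilates $f$.

Glue these local weights, and the weight $1$ over $\cG\setminus\cK$, with a
partition of unity on $\cG$. Both positivity and the equation $R_wf(z)=0$ are
preserved by convex combinations whose coefficients depend only on $z$. The
resulting weight is as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:angles}]
If (2) fails, apply Theorem~\ref{thm:global}(2), with $D$ the closed unit ball
and $\cK$ the set of planes that meet $D$ and have direction in $\Sigma$. The
transform also vanishes near every plane that misses $D$. So (1) fails.

Suppose that (2) holds, and that $f\neq0$ is as in (1). The support of $R_wf$
is compact, so $R_wf$ vanishes on all planes with direction in a neighborhood
$\Sigma'$ of $\Sigma$. For large $\lambda$ let $x_0$ be a point of $\supp f$
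farthest from $\lambda\nu$, and put
$$
\rho(x)=|x_0-\lambda\nu|^2-|x-\lambda\nu|^2.
$$
A rotation $\mathcal R$ close to the identity takes the direction of $\nu$ to
that of $d\rho(x_0)$. The planes $x_0+\mathcal R\Pi$, with $\Pi\in\Sigma$ and
$\Pi\perp\nu$, form a complete set. They touch the ball $\{\rho\geq0\}$ at
$x_0$ and meet it nowhere else, and their directions lie in $\Sigma'$.
Theorem~\ref{thm:main} gives $x_0\notin\supp f$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:parameters}]
If $k=n-1$, the only conormals of a touching leaf are the multiples of $\nu_0$.

The triples $(z,\nu,\xi)$, with $z\in H_{x_0}$ and $\nu,\xi$ conormal to $G_z$
at $x_0$, form a manifold of dimension $\dim\cG+n-k$. If $\dim\cG<n+k$, this is
less than $2n$, so the pairs $(\nu,\xi)$ that occur form a null set. By
Fubini's theorem, for almost every $\nu_0$ some $\xi$ is conormal to no leaf
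that is conormal to $\nu_0$.

Finally let $k\leq n-2$, and fix $\nu\neq0$. For each unit $\eta\perp\nu$
choose $\Pi\in\Gr_k(\RR^n)$ orthogonal to $\nu$ and $\eta$. Then choose a
$2k$-dimensional disc through $\Pi$ in the Grassmannian, on which the equations
$\nu|_{\Pi'}=\eta|_{\Pi'}=0$ have an invertible differential at $\Pi'=\Pi$. For
all $(\nu',\eta')$ in a compact neighborhood of $(\nu,\eta)$, the corresponding
equations have a solution in the disc. It depends continuously on
$(\nu',\eta')$, and the inverse of the differential is uniformly bounded.

Finitely many of these neighborhoods contain all pairs with $\nu'$ near $\nu$
and $\eta'\perp\nu'$ a unit vector. Let $\cG$ be the disjoint union, over the
corresponding discs, of the manifolds of affine planes with direction in the
disc. Then $\dim\cG=2k+(n-k)=n+k$. At a strictly convex boundary point with
normal $\nu'$, the solutions just found give a compact set of touching planes.
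It is stably complete by Lemma~\ref{lemma:transversal}.
\end{proof}

\end{document}
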